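# The Kadison–Singer problem on ℓ_p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson's paving conjecture on ℓ_p for every 1 < p < ∞, and show that the number of blocks needed for an ε-paving is ε^{−2+o(1)}. Consequently, every character of the diagonal algebra has a unique norm-one extension to B(ℓ_p). The main step is a selector form of Weaver's conjecture in L_p. The proof does not use interlacing polynomials.

## 1. Introduction

Scalars are real or complex, and 1/p + 1/q = 1. For an operator T on ℓ_p, write $T_I=P_ITP_I$, where $P_I$ is the coordinate projection onto I. Let $r_p(\varepsilon)$ be the least r such that every bounded T with zero diagonal admits a partition $\mathbb N=I_1\cup\dots\cup I_r$ with
$$\|T_{I_k}\|\le\varepsilon\|T\|\qquad(1\le k\le r).$$
The paving problem asks whether $r_p(\varepsilon)$ is finite.

### Previous results

For p = 2 the problem is equivalent to the Kadison–Singer problem [An]. Marcus, Spielman and Srivastava [MSS] solved it by proving Weaver's conjecture [We]. The correct order is $r_2(\varepsilon)\asymp\varepsilon^{-2}$ [CEKP, RS]. Bownik [B2] proved strong selector forms of Weaver's conjecture. A *selector* of disjoint sets $J_k$ consists of one element from each $J_k$.

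For p = 1 and p = ∞ the norm depends only on the moduli of the entries, and paving is classical [BHKW, BT2]. For other p, Bourgain and Tzafriri [BT1, BT2] proved restricted invertibility: a bounded matrix on $\ell_p^n$ with unit diagonal has *one* well-invertible principal submatrix of proportional size. Iterating this gives O(log n) blocks. Schechtman [Sc] proved paving for Schatten norms with 2 < p < ∞. Paving for the ℓ_p operator norm is recorded as open in Bownik's survey [B1].

Recent work gives new and algorithmic proofs of the Hilbert space theorem [AS, EJ, Ka], higher-rank versions [Ka], and paving over arbitrary maximal abelian subalgebras [OA]. All of these paving and partition results concern Hilbert space. To my knowledge, finiteness of $r_p(\varepsilon)$ was not known for any $p\notin\{1,2,\infty\}$.

### New results

**Theorem A (paving).** Let $1<p<\infty$ and $\eta>0$. For $0<\varepsilon<1$,
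$$\frac{\varepsilon^{-2}}{4\max(p,q)}\le r_p(\varepsilon)\le C_{p,\eta}\,\varepsilon^{-2-\eta}.$$

**Theorem B (Weaver's conjecture in L_p).** Let $2<p<\infty$. Suppose that a sequence $(a_i)$ in $L_p$ satisfies $\|a_i\|_p\le\delta$ and $\|\sum x_ia_i\|_p\le\|x\|_p$ for all x. Then any disjoint index sets $J_k$ with $|J_k|\ge r\ge2$ have a selector J such that
$$\Big\|\sum_{i\in J}x_ia_i\Big\|_p\le C_p(\log r)^3\big(r^{1/p-1/2}+\delta\big)\|x\|_p\quad\text{for all }x.$$

The power of r is sharp: take n Rademacher functions multiplied by $(n^{1/p-1/2})/\sqrt p$, with n large.

**Theorem C (selector paving).** Let $1<p<\infty$, $p\neq2$, and $\varepsilon>0$. There is $r=r(p,\varepsilon)$ such that, for every zero-diagonal T on ℓ_p, any disjoint sets of size at least r have a selector J with $\|T_J\|\le\varepsilon\|T\|$.

**Corollary D.** Let $1<p<\infty$.

1. *(Kadison–Singer.)* Every character of the diagonal algebra $\ell_\infty\subset B(\ell_p)$ has exactly one norm-one linear extension to $B(\ell_p)$.
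2. *(Bourgain–Tzafriri, partition form.)* If $\|T\|\le K$ on ℓ_p and $|t_{ii}|\ge1$ for all i, then ℕ splits into at most $C_{p,\eta}K^{2+\eta}$ sets I with $\|T_I^{-1}\|\le2$ on $\ell_p(I)$.
3. *(Feichtinger.)* If p > 2, every normalized sequence in $L_p[0,1]$ satisfying $\|\sum x_ia_i\|_p\le K\|x\|_p$ is a finite union of sequences equivalent to unit vector bases of ℓ_p-spaces.

Our constants blow up as p → 2. For p = 2, the upper bound in Theorem A is quoted from [RS].

### Method and credits

Section 2 shows that good selectors exist if a random set can be repaired by few deletions, made separately on each level set of an arbitrary weight. Its minimax over weights is inspired by the proof of the Komlós conjecture by Guo, Fang and Lu [GFL], and its sequential choice by the simplification in [KL].

Section 3 is the central step. It derives such a repair from a single estimate in expectation, using linear programming duality and Marton's coupling [Ma].

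Section 4 proves that estimate in L_p. It combines symmetrization and contraction, superposition with random signs as in Nikishin's theorem and [BT1], and Marcinkiewicz's integration over levels. Sections 5 and 6 deduce the remaining results.

By compactness it suffices to prove the upper bounds for finite index sets. By transposition we may assume p > 2.

## 2. From pruning to selection

Throughout, V is a finite set, $0<\rho\le10^{-4}$, and $L=\log(1/\rho)$. Logarithms are natural. A *ρ-random* subset contains each element independently with probability ρ. We write μ for its law, the ground set being clear from context. A family of sets is *hereditary* if it is closed under taking subsets.

A *weight* is a function $w:V\to\{2^{-m}:m\in\mathbb Z\}$. Its *levels* are the sets $V_m=\{i:w_i=2^{-m}\}$. Put $w(A)=\sum_{i\in A}w_i$ and $W=w(V)$.

**Definition.** An *α-pruning* for w is a collection of maps $\tau_m:2^{V_m}\to2^{V_m}$ with $\tau_m(s)\subset s$ such that, for ρ-random $\sigma_m\subset V_m$,
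$$\sum_m2^{-m}\,\mathbb E|\sigma_m\setminus\tau_m(\sigma_m)|\le\alpha\rho W.$$
Its *outputs* are all the sets $\bigcup_m\tau_m(s_m)$ with $s_m\subset V_m$. A hereditary family $\mathcal G\subset2^V$ is *α-prunable* if every weight has an α-pruning whose outputs all lie in $\mathcal G$.

By intersecting the maps, we see that the intersection of two α-prunable families is 2α-prunable.

Say that $\mathcal G$ *half-covers* J if there is a random $\tau\in\mathcal G$ with $\mathbb P(i\in\tau)\ge1/2$ for every $i\in J$. In that case, for all numbers $f_i\ge0$,
$$\sum_{i\in J}f_i\le2\max_{\tau\in\mathcal G}\sum_{i\in\tau}f_i.\tag{1}$$

**Proposition 1.** Let V be partitioned into sets $J_1,\dots,J_n$ of size $r\ge10^6$, and let $\rho=100/r$. Suppose that $\mathcal G$ is 1/200-prunable. Then there is a rule which, given the previous choices $i_1,\dots,i_{k-1}$, offers at least r/2 elements of $J_k$, with the following property. Whichever offered element $i_k$ is chosen at each step, $\mathcal G$ half-covers $\{i_1,\dots,i_n\}$.

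*Proof.* For a hereditary family $\mathcal D$ and $d\in\mathbb Z_{\ge0}^n$, consider the following game. In round k, a guard forbids at most $d_k$ elements of $J_k$. An opponent then either passes or takes one unforbidden element of $J_k$. The guard wins if the final set of taken elements lies in $\mathcal D$. Let $A(\mathcal D)$ be the set of d for which the guard has a winning strategy.

*Step 1: a counting inequality of Sauer–Shelah type.* Let $G=(G_1,\dots,G_n)$ have independent geometric coordinates, with $\mathbb P(G_k\ge l)=(1-\rho)^l$ for integers $l\ge0$. We claim that
$$\mu(\mathcal D)\le\mathbb P(G\in A(\mathcal D)).\tag{2}$$
We use induction on n, the case n = 0 being trivial. For $t\subset J_1$, let $\mathcal D_t=\{s\subset V\setminus J_1:s\cup t\in\mathcal D\}$. For $d'\in A(\mathcal D_\emptyset)$, let
$$F(d')=\{i\in J_1:d'\notin A(\mathcal D_{\{i\}})\}.$$
Then $(G_1,d')\in A(\mathcal D)$ whenever $G_1\ge|F(d')|$. This event has probability $(1-\rho)^{|F(d')|}$.

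By heredity, $d'\in A(\mathcal D_t)$ implies both $d'\in A(\mathcal D_\emptyset)$ and $t\cap F(d')=\emptyset$. For ρ-random t, the last event also has probability $(1-\rho)^{|F(d')|}$. Therefore
$$\mu(\mathcal D)=\mathbb E_t\,\mu(\mathcal D_t)\le\mathbb E_t\,\mathbb P\big((G_2,\dots,G_n)\in A(\mathcal D_t)\big)\le\mathbb P(G\in A(\mathcal D)).$$

*Step 2: one weight.* Let w be a weight that is constant on each $J_k$. Take a 1/200-pruning with outputs in $\mathcal G$. Let $\mathcal D_m$ consist of all subsets of values of $\tau_m$, and put $\Delta_m=\mathbb E|\sigma_m\setminus\tau_m(\sigma_m)|$. By Jensen's inequality,
$$e^{-5\Delta_m}\le\sum_{t\in\mathcal D_m}\ \sum_{t\subset s\subset V_m}\mu(s)e^{-5|s\setminus t|}\le\mu(\mathcal D_m)(1+2e^{-5}\rho)^{|V_m|}.$$

Consider the game for $\mathcal D_m$ on the sets $J_k\subset V_m$. Let $D_m$ be the least coordinate sum of a vector in $A(\mathcal D_m)$. Since $\mathbb E(1-\rho)^{-G_k/2}=1+\sqrt{1-\rho}\le2$, inequality (2) and Markov's inequality give
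$$\mu(\mathcal D_m)\le2^{|V_m|/r}e^{-\rho D_m/2}.$$
Combining these bounds and using $\rho r=100$ gives
$$D_m\le|V_m|/20+10\Delta_m/\rho.$$
Hence $\sum_m2^{-m}D_m\le W/10$. A guard who plays a winning strategy separately on each level wins the game for $\mathcal G$.

*Step 3: all weights at once.* Given positive numbers $\omega_1,\dots,\omega_n$, round each up to a power of 2 and apply Step 2. This gives $d\in A(\mathcal G)$ with
$$\sum_k\omega_kd_k\le\frac r4\sum_k\omega_k.$$
We may assume that all $d_k\le r$. By the finite minimax theorem, there is a random $d\in A(\mathcal G)$ with $\mathbb Ed_k\le r/4$ for every k.

Fix a winning strategy for each d and play all these games simultaneously. In round k, offer the elements of $J_k$ that are forbidden with probability at most 1/2. There are at least r/2 of them. Once $i_k$ is chosen, the opponent takes it in every game where it is allowed, and passes in the others. The random set of taken elements lies in $\mathcal G$ and contains each $i_k$ with probability at least 1/2. ∎

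## 3. A criterion for pruning

Write H for Shannon entropy. We use the following form of Marton's coupling.

**Lemma 2.** Let σ be a ρ-random subset of a finite set E. Let Z be a finite-valued random variable on the same space, and let $0<\beta\le1$. On an extension of the space there is a ρ-random $\sigma'\subset E$, independent of Z, such that
$$\mathbb E|\sigma\triangle\sigma'|\le\beta\rho|E|+H(Z)/\beta.$$

*Proof.* Order E. Put $\xi_i=1_{i\in\sigma}$ and $t_i=\mathbb P(\xi_i=1\mid Z,\xi_{<i})$. The joint law of (Z, σ) can be generated by setting $\xi_i=1_{u_i\le t_i}$, where the $u_i$ are independent, uniform on [0,1], and independent of Z. Put $\sigma'=\{i:u_i\le\rho\}$. Then σ′ is ρ-random and independent of Z, and $\mathbb E|\sigma\triangle\sigma'|=\sum_i\mathbb E|t_i-\rho|$.

Let kl denote binary relative entropy. The chain rule gives
$$\sum_i\mathbb E\,\mathrm{kl}(t_i\|\rho)=I(\sigma;Z)\le H(Z).$$
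For $|x|\le1$,
$$\mathrm{kl}(t\|\rho)\ge xt-\log(1+\rho(e^x-1))\ge x(t-\rho)-\rho x^2.$$
Taking $x=\pm\beta$ gives $|t-\rho|\le\beta\rho+\mathrm{kl}(t\|\rho)/\beta$, which proves the bound. To realize σ′ on an extension of the original space, sample it from its conditional law given (Z, σ). ∎

**Proposition 3.** There is an absolute constant c > 0 such that the following holds with $\kappa=c/L^2$. Let w be a weight, and let $\mathcal B$ be a family of nonempty subsets of V. For $s\subset V$, put
$$\Phi(s)=\max\Big\{w\Big(s\cap\bigcup_tb_t\Big)-\kappa\sum_tw(b_t)\Big\},$$
where the maximum is over finite, possibly empty, lists $(b_t)$ in $\mathcal B$. Suppose that
$$\mathbb E\Phi(\sigma)\le\kappa\rho W\tag{3}$$
for ρ-random $\sigma\subset V$. Then w has a 1/400-pruning none of whose outputs contains a member of $\mathcal B$.

*Proof.* Put $\beta=1/8000$. Choose θ, the reciprocal of a positive integer, and then a positive integer j, such that
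$$\theta\log\frac e{\theta\rho}\le\beta^2,\qquad2^{1-j}\le\beta^2\theta^2\rho.\tag{4}$$
We can take $1/\theta=O(L)$ and $j=O(L)$. Choose c so that $j\kappa\le\beta\theta$.

*Step 1: a linear program.* Introduce variables $h(i,s)\ge0$ for $i\in s\subset V_m$. Minimize
$$\sum_m\mathbb E\sum_{i\in\sigma_m}w_ih(i,\sigma_m)$$
subject to
$$\sum_m\sum_{i\in b\cap V_m}w_ih(i,X\cap V_m)\ge w(b)\qquad(b\in\mathcal B,\ b\subset X\subset V).$$
The choice $h\equiv1$ is feasible. Let v be the optimal value. For an optimal h, set $\tau_m(s)=\{i\in s:h(i,s)<1\}$. By the constraints, no output contains a member of $\mathcal B$. The expected deleted weight is at most v. It therefore suffices to prove that $v\le20\beta\rho W$.

Let $\Lambda(b,X)\ge0$ be an optimal dual solution. For $s\subset V_m$, define
$$\Lambda(b)=\sum_X\Lambda(b,X),\qquad\Lambda_m(b\mid s)=\frac1{\mu(s)}\sum_{X:\,X\cap V_m=s}\Lambda(b,X),$$
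where μ is the law of $\sigma_m$. Then $\mathbb E\Lambda_m(b\mid\sigma_m)=\Lambda(b)$. Strong duality and the dual constraints give
$$\sum_b\Lambda(b)w(b)=v,\qquad\sum_{b\ni i}\Lambda_m(b\mid s)\le1_{i\in s}\quad(i\in V_m).\tag{5}$$
In particular, the numbers $\lambda_i=\sum_{b\ni i}\Lambda(b)$ satisfy $\lambda_i\le\rho$ and $\sum_iw_i\lambda_i=v$.

Choose a positive multiple R of 1/θ that exceeds every sum $\sum_b\Lambda_m(b\mid s)$. Let $b_1,\dots,b_{\theta R}$ be independent, each equal to b with probability $\Lambda(b)/R$ and empty otherwise. Put $U_t=b_1\cup\dots\cup b_t$ and $U=U_{\theta R}$. We have
$$\theta\lambda_i/2\le\mathbb P(i\in U)\le\theta\rho,$$
and hence
$$\mathbb Ew(U)\ge\theta v/2,\qquad\mathbb E\sum_tw(b_t)=\theta v.\tag{6}$$
We will cover U, up to a small error, by j random sets.

*Step 2: one level.* Fix m. We claim that $U_t\cap V_m$ can be coupled with a ρ-random $\sigma_m\subset V_m$ so that
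$$\mathbb E|(U_t\cap V_m)\setminus\sigma_m|\le2\beta\rho|V_m|\,t/R.\tag{7}$$
This is trivial for t = 0. Suppose that it holds for some $t<\theta R$. By subadditivity of entropy and (4),
$$H(U_t\cap V_m)\le|V_m|\,\theta\rho\log\frac e{\theta\rho}\le\beta^2\rho|V_m|.$$
Lemma 2 gives a ρ-random $\sigma'\subset V_m$, independent of $U_t\cap V_m$, with $\mathbb E|\sigma'\triangle\sigma_m|\le2\beta\rho|V_m|$.

Conditionally on these three sets, let $b_{t+1}$ equal b with probability $\Lambda_m(b\mid\sigma')/R$, and let it be empty otherwise. Then $b_{t+1}$ has the required law and is independent of $U_t\cap V_m$. Thus $U_{t+1}\cap V_m$ has the required law. By (5),
$$\mathbb E|(b_{t+1}\cap V_m)\setminus\sigma_m|\le\mathbb E|\sigma'\setminus\sigma_m|/R.$$
This proves (7) for t + 1.

*Step 3: all levels.* Return to the independent list $(b_t)$. For each m, sample $\sigma_m$ from its conditional law given $U\cap V_m$ in the coupling (7). Each $\sigma_m$ is ρ-random, though different $\sigma_m$ may be dependent, and
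$$\mathbb E\,w\Big(U\setminus\bigcup_m\sigma_m\Big)\le2\beta\theta\rho W.\tag{8}$$

Process the levels in increasing order of m. Use Lemma 2, with parameter βθ, to replace $\sigma_m$ by a ρ-random $\sigma_m'$ independent of $(\sigma'_{m-j},\sigma'_{m-2j},\dots)$. That tuple has entropy at most $\sum_{k\ge1}|V_{m-kj}|$. By (4),
$$\sum_m2^{-m}\,\mathbb E|\sigma_m\triangle\sigma_m'|\le\beta\theta\rho W+\frac W{\beta\theta}\sum_{k\ge1}2^{-kj}\le2\beta\theta\rho W.\tag{9}$$

For each residue a modulo j, the set $\sigma^{(a)}=\bigcup_{m\equiv a}\sigma_m'$ is a ρ-random subset of $\bigcup_{m\equiv a}V_m$. Since Φ is increasing, (3) and (6) give
$$\mathbb E\,w(U\cap\sigma^{(a)})\le\mathbb E\Phi(\sigma^{(a)})+\kappa\,\mathbb E\sum_tw(b_t)\le\kappa\rho W+\kappa\theta v.$$
Sum over a and use (6), (8) and (9):
$$\theta v/2\le4\beta\theta\rho W+j\kappa\rho W+j\kappa\theta v\le5\beta\theta\rho W+\theta v/4.$$
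Thus $v\le20\beta\rho W$. ∎

## 4. Weaver's conjecture in L_p

Fix $2<p<\infty$ and a family $(a_i)_{i\in V}$ in $L_p$. For $\tau\subset V$, define
$$B(\tau)=\sup_{\|x\|_p\le1}\Big\|\sum_{i\in\tau}x_ia_i\Big\|_p=\sup_{\|y\|_q\le1}\Big(\sum_{i\in\tau}|\langle y,a_i\rangle|^q\Big)^{1/q}.$$
Also put
$$B=B(V),\qquad S=\sup_{\|x\|_p\le1}\Big\|\Big(\sum_i|x_ia_i|^2\Big)^{1/2}\Big\|_p,\qquad\delta=\max_i\|a_i\|_p.$$
Then $\delta\le S\le B$, where the second inequality follows by averaging over signs. By (1),
$$B(J)\le2\max_{\tau\in\mathcal G}B(\tau)\quad\text{whenever }\mathcal G\text{ half-covers }J.\tag{10}$$

**Proposition 4.** For a suitable $C_p$, the family of all $\tau\subset V$ satisfying
$$B(\tau)\le C_pL^3\big(\rho^{1/q}B+\rho^{1/2-1/p}S+\delta\big)$$
is 1/400-prunable.

*Proof.* We may assume that the scalars are real. Indeed, replacing $a_i$ by $(\operatorname{Re}a_i,\operatorname{Im}a_i)$ on two copies of the measure space changes all these quantities by at most absolute factors. We may also assume that the $a_i$ are not all zero, and we discard the set where they all vanish. Fix a weight w.

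*Step 1: a cost function.* Put $p_1=p(1+1/L)$, and let $q_1<q$ be its conjugate exponent. Define
$$\psi(t)=\min(t^2,|t|^{q_1}),\qquad\phi(t)=(|t|-1)_+.$$
Then $\phi\le\psi$. Considering $|x|\le1$ and $|x|>1$ separately gives
$$xz\le\psi(x)+z^2+|z|^{p_1}.\tag{11}$$
The function $u\mapsto\psi(\sqrt u)$ is concave and subadditive. Hence, for independent random signs $\epsilon_t$,
$$\mathbb E\,\psi\Big(\sum_t\epsilon_tx_t\Big)\le\sum_t\psi(x_t).\tag{12}$$

Let $\xi_i,\xi_i'$ be independent Bernoulli variables of mean ρ, and put $\zeta_i=\xi_i-\xi_i'$. Define, pointwise on the measure space,
$$Z=\sum_i\zeta_iw_i^{1/p}a_i,\qquad g=(\mathbb E|Z|^{p_1})^{1/p_1}>0.$$
Rosenthal's inequality [Ro] states that independent mean-zero variables $X_i$ satisfy
$$\Big\|\sum X_i\Big\|_{p_1}\le C_p\Big[\Big(\sum\mathbb EX_i^2\Big)^{1/2}+\Big(\sum\mathbb E|X_i|^{p_1}\Big)^{1/p_1}\Big]\qquad(2\le p_1\le2p).$$
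Since $p_1>p$ and $\rho^{1/p_1}\le e\rho^{1/p}$, it gives
$$g\le C_p\Big[\rho^{1/2}\Big(\sum w_i^{2/p}a_i^2\Big)^{1/2}+\rho^{1/p}\Big(\sum w_i|a_i|^p\Big)^{1/p}\Big].$$
Consequently,
$$\|g\|_p\le C_p\big(\rho^{1/2}S+\rho^{1/p}\delta\big)W^{1/p}.\tag{13}$$

Take κ from Proposition 3, and define γ by $2\gamma\|g\|_p^p=\kappa\rho W$. For $y\in L_q$, put
$$F_i(y)=w_i^{-1/q}\langle y,a_i\rangle,\qquad\Psi(y)=\int\gamma g^p\,\psi\Big(\frac y{\gamma g^{p-1}}\Big),$$
$$Q(y)=\rho\sum_iw_i\psi(F_i(y))+\Psi(y).$$
These quantities are finite because $\psi(t)\le|t|^q$. Let $\mathcal B$ consist of the nonempty sets b for which some y satisfies
$$|F_i(y)|\ge2\ \text{ for all }i\in b,\qquad Q(y)\le\kappa w(b).$$

*Step 2: verification of (3).* Let $(b_t)$ be a list in $\mathcal B$, with witnesses $y_t$, and put $Y=\sum_t\epsilon_ty_t$. Since φ is even and convex, $\mathbb E\phi(F_i(Y))\ge1$ for every $i\in\bigcup_tb_t$. By (12), $\mathbb EQ(Y)\le\kappa\sum_tw(b_t)$. Thus, for $\sigma=\{i:\xi_i=1\}$,
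$$\Phi(\sigma)\le\sup_y\Big[\sum_i\xi_iw_i\phi(F_i(y))-Q(y)\Big]\le\sup_y\Big[\sum_i(\xi_i-\rho)w_i\phi(F_i(y))-\Psi(y)\Big].$$
By Jensen's inequality, replacing $\xi_i-\rho$ by the symmetric variable $\zeta_i$ does not decrease the expectation of the last supremum.

We next remove φ by the contraction principle. For any real functions f and G on a set, any $c'\ge0$, and a random sign ε,
$$\mathbb E\sup(G+\epsilon c'\phi\circ f)\le\mathbb E\sup(G+\epsilon c'f).$$
Indeed, since φ is 1-Lipschitz, twice the left side is at most
$$\sup_{y,y'}\big[G(y)+G(y')+c'|f(y)-f(y')|\big],$$
which equals twice the right side.

Apply this to each i in turn. Since $\sum_i\zeta_iw_iF_i(y)=\int yZ$, inequality (11) yields
$$\mathbb E\Phi(\sigma)\le\mathbb E\sup_y\Big[\int yZ-\Psi(y)\Big]\le\mathbb E\int\gamma g^p\Big(\frac{Z^2}{g^2}+\frac{|Z|^{p_1}}{g^{p_1}}\Big)\le2\gamma\|g\|_p^p=\kappa\rho W.$$

*Step 3: integration over levels.* Proposition 3 gives a 1/400-pruning whose outputs contain no member of $\mathcal B$. Each output τ therefore satisfies
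$$\kappa\,w\{i\in\tau:|F_i(y)|\ge2\}\le Q(y)\qquad\text{for all }y\in L_q.$$
Apply this to y/t and integrate against $qt^{q-1}\,dt$ over $(0,\infty)$. Because $q_1<q<2$,
$$\int_0^\infty\psi(x/t)\,qt^{q-1}\,dt=\Big(\frac q{q-q_1}+\frac q{2-q}\Big)|x|^q\le C_pL|x|^q.$$
The powers of g cancel, since $q(p-1)=p$. We obtain
$$\kappa2^{-q}\sum_{i\in\tau}|\langle y,a_i\rangle|^q\le C_pL\big(\rho B^q+\gamma^{1-q}\big)\|y\|_q^q.$$
Thus
$$B(\tau)\le C_p(L/\kappa)^{1/q}\big(\rho^{1/q}B+\gamma^{-1/p}\big).$$
By (13), $\gamma^{-1/p}\le C_p\kappa^{-1/p}(\rho^{1/2-1/p}S+\delta)$. Since $\kappa=c/L^2$, the proposition follows. ∎

**Proof of Theorem B.** After enlarging $C_p$, we may assume $r\ge10^6$. Shrink each $J_k$ to size r. Apply Propositions 4 and 1 with $\rho=100/r$, and then apply (10). Finally, use $S\le B\le1$ and $1/q>1/2-1/p$. ∎

## 5. Paving

To obtain the exponent 2, we reduce the norm and the square function with the same partition. This requires one more prunable family.

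**Lemma 5.** Let $M=(M_{xi})$ be a finite nonnegative matrix with columns indexed by V. Suppose that its row and column sums are at most 1 and its entries are at most ρ. Then, for an absolute constant C, the family
$$\Big\{\tau:\sum_{i\in\tau}M_{xi}\le C\rho L^2\text{ for every row }x\Big\}$$
is 1/400-prunable.

*Proof.* Fix a weight w. Let $E_{x,l}=\{i:2^{-l}<M_{xi}\le2^{1-l}\}$. Only integers l with $2^{-l}<\rho$ occur, and sums over l below are restricted to these. Each $E_{x,l}$ has at most $2^l$ elements. For fixed l, each i lies in at most $2^l$ of these sets.

Let D consist of all i for which some $E_{x,l}$ contains both i and an element i′ with $w_i\le2^{-3l}w_{i'}$. Then
$$w(D)\le\sum_l4^l2^{-3l}W\le2\rho W.$$
Each set $E_{x,l}\setminus D$ meets at most 3l levels.

Obtain $\tau_m(s)$ by deleting from s the set D and every $E_{x,l}$ for which
$$|s\cap E_{x,l}|>2\rho|V_m\cap E_{x,l}|+2l+1.$$
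A binomial variable X with parameters N and ρ satisfies $\mathbb Ee^X\le e^{2\rho N}$. Hence, given $i\in\sigma_m\cap E_{x,l}$, the displayed event has probability at most $e^{-2l}$. Since $\sum_l2^le^{-2l}\le2\rho$, we have defined a 4ρ-pruning, and $4\rho\le1/400$.

Every output satisfies $|\tau\cap E_{x,l}|\le2\rho|E_{x,l}|+9l^2$. Therefore
$$\sum_{i\in\tau}M_{xi}\le4\rho+18\sum_ll^22^{-l}\le C\rho L^2.\qquad∎$$

For a matrix T on $\ell_p^n$, let S(T) be the quantity S associated with its columns. Thus $S(T)\le\|T\|$, and $S(T)^2$ is the norm of $(|t_{ij}|^2)$ on $\ell_{p/2}^n$.

**Proposition 6.** Let $p>2$ and $r\ge10^6$. For every zero-diagonal T on $\ell_p^n$, there is a partition of [n] into r classes I such that
$$\|T_I\|\le\Gamma\big(r^{-1/2}\|T\|+S(T)\big),\qquad S(T_I)\le\Gamma r^{-1/2}S(T),$$
where $\Gamma=C_p(\log r)^3$.

*Proof.* Assume $T\ne0$.

*Step 1: the Schur test.* Put $A=(|t_{ij}|^2)$ and $a=p/2$. Choose a matrix $A'\ge A$ with strictly positive entries whose norm λ on $\ell_a^n$ is at most $2S(T)^2$. Let $u\ge0$ be a unit vector attaining this norm, and put $v=A'u$. Lagrange's condition gives
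$$(A')^{\mathsf T}v^{a-1}=\lambda^au^{a-1},$$
with powers taken coordinatewise. In particular, u and v are strictly positive. Define
$$M_{ij}=\frac14\Big(\frac{A_{ij}u_j}{v_i}+\frac{A_{ji}v_j^{a-1}}{\lambda^au_i^{a-1}}\Big).$$
This matrix has zero diagonal and row sums at most 1/2.

Suppose that a set I satisfies
$$\sum_{j\in I}M_{ij}\le\beta\qquad(i\in I).\tag{14}$$
For $x\ge0$, Hölder's inequality gives
$$\sum_{i\in I}\Big(\sum_{j\in I}A_{ij}x_j\Big)^a\le\sum_{i,j\in I}(4\beta v_i)^{a-1}A_{ij}u_j^{1-a}x_j^a\le(4\beta\lambda)^a\sum_{j\in I}x_j^a.$$
Thus (14) implies $S(T_I)^2\le8\beta S(T)^2$.

*Step 2: an ordering.* The series $z=\sum_{k\ge0}(M^{\mathsf T})^k\mathbf 1$ converges to a positive vector with $M^{\mathsf T}z\le z$. Relabel the indices so that $z_1\ge\dots\ge z_n$. Then
$$\sum_{i<j}M_{ij}\le\sum_iz_iM_{ij}/z_j\le1.$$

*Step 3: the partition.* Put $V=[n]\times[r]$, $J_j=\{j\}\times[r]$ and $\rho=100/r$. A selector is then the same as a colouring $c:[n]\to[r]$. We define two prunable families on V.

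First, let $a_{(j,c)}$ be $Te_j$ placed in the c-th summand of the ℓ_p-sum of r copies of $\ell_p^n$. These vectors have $B=\|T\|$ and $\delta\le S=S(T)$. Let $\mathcal G_1$ be the family in Proposition 4.

Second, define a matrix on V whose $((i,c),(j,c))$ entry is $M_{ij}$ when $i<j$ and $M_{ij}\le\rho$, and whose other entries are zero. By Step 2, Lemma 5 applies. Let $\mathcal G_2$ be the resulting family.

Apply Proposition 1 to $\mathcal G_1\cap\mathcal G_2$. At step j, choose an offered colour c that minimizes
$$\sum_{i<j,\ c(i)=c}(M_{ij}+M_{ji}).$$
The sum of these quantities over all colours is at most 3/2. Hence the chosen one is at most $3/r\le\rho$.

Let I be a colour class. The required bound on $\|T_I\|\le\|TP_I\|$ follows from (10) and $1/q>1/2$.

For $i\in I$, our choices ensure that $\sum_{j\in I,\,j<i}M_{ij}\le\rho$. They also ensure that $M_{ij}\le\rho$ for all $j\in I$ with $j>i$. Applying (1) to $\mathcal G_2$ therefore gives $\sum_{j\in I,\,j>i}M_{ij}\le2C\rho L^2$. So (14) holds with $\beta=O((\log r)^2/r)$, which proves the bound on $S(T_I)$. ∎

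**Proof of the upper bound in Theorem A.** Let $\|T\|=1$. Fix $r=r(p,\eta)\ge10^6$ so large that
$$\vartheta:=\Gamma r^{-1/2}\le\tfrac12r^{-1/(2+\eta)}.$$
Apply Proposition 6 repeatedly inside each class. After k rounds there are $r^k$ classes. Let $N_k$ and $S_k$ be the maxima of $\|T_I\|$ and $S(T_I)$ over these classes. Then $S_k\le\vartheta^k$ and $N_{k+1}\le\vartheta N_k+\Gamma\vartheta^k$. Hence
$$N_k\le(1+k\sqrt r)\,\vartheta^k\le\sqrt r\,(r^k)^{-1/(2+\eta)}.$$
The least k for which the right side is at most ε satisfies $r^k\le C_{p,\eta}\varepsilon^{-2-\eta}$. ∎

**Proof of Theorem C.** Let $p>2$ and $\|T\|=1$. The matrix $M_{ji}=|t_{ij}|^p$ has row and column sums at most 1. Shrink the given sets to size $t^3$, where $t\ge10^6$, and put $\rho=100/t$. We thin three times. Each time we cut what remains of each given set into pieces of size t, and keep a selector of the pieces.

First, join i and j if $\max(M_{ij},M_{ji})>\rho$. This graph has no loops and has maximum degree at most t/50. Haxell's theorem [Ha] states that disjoint vertex sets of size at least twice the maximum degree have an independent selector. Keep such a selector.

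Second, apply Lemma 5, Proposition 1 and (1) to the restriction of M to the kept indices. The surviving set I satisfies
$$\|P_ITe_j\|_p^p\le C(\log t)^2/t\qquad(j\in I).$$

Third, apply Theorem B to the vectors $P_ITe_j$, $j\in I$. This gives a selector $J\subset I$ of the original sets with
$$\|T_J\|\le C_p(\log t)^4\big(t^{1/p-1/2}+t^{-1/p}\big).$$
The right side is at most ε for large t. ∎

## 6. The lower bound and the corollary

**Proof of the lower bound in Theorem A.** Let $p\ge2$ and fix r. Define disjoint layers $\Omega_1,\dots,\Omega_{2r}$ as follows. The layer $\Omega_1$ is a point, and $\Omega_k=\{\pm1\}^{\Omega_{<k}}$, where $\Omega_{<k}$ is the union of the earlier layers. Let ν be the probability measure that is uniform on each layer and gives each layer mass 1/(2r). Define
$$(Tf)(\omega)=\sum_{j\in\Omega_{<k}}\omega_j\sqrt{\nu(j)}\,f(j)\qquad(\omega\in\Omega_k).$$
Then T has zero diagonal. Khintchine's inequality on each layer gives $\|Tf\|_p\le\sqrt p\,\|f\|_2$, so $\|T\|\le\sqrt p$ on $L_p(\nu)$. A diagonal isometry identifies $L_p(\nu)$ with some $\ell_p^n$.

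Given a partition into r classes, put $T'=\sum_IT_I$. Let f have independent random signs as its values. Then $\|T'\|^2\ge\mathbb E\|T'f\|_2^2$. The right side is half the probability that two independent ν-random points lie in the same class and in different layers. Thus
$$\max_I\|T_I\|^2=\|T'\|^2\ge\frac12\Big(\frac1r-\frac1{2r}\Big)=\frac1{4r}.$$
An ε-paving of T into r classes therefore requires $r\ge1/(4p\varepsilon^2)$. ∎

**Proof of Corollary D.** (1) A character is the limit along an ultrafilter $\mathcal U$. The functional $X\mapsto\lim_{\mathcal U}x_{ii}$ is one norm-one extension. Let $\varphi$ be any such extension. For $I\in\mathcal U$, put $P=P_I$ and $Q=1-P$. If $\|X\|\le1$, then for every scalar t,
$$|1+t\varphi(QX)|\le\|P+tQX\|\le(1+|t|^p)^{1/p}.$$
Letting t → 0 gives $\varphi(QX)=0$. By transposition, $\|P+tXQ\|\le(1+|t|^q)^{1/q}$, so also $\varphi(XQ)=0$. Hence $\varphi(X)=\varphi(X_I)$.

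One class of every finite partition belongs to $\mathcal U$. By Theorem A, $\varphi$ therefore vanishes on all zero-diagonal operators. This determines $\varphi$.

(2) Let D be the diagonal part of T. Then $\|T-D\|\le2K$. Pave T − D into blocks of norm at most 1/2, and invert each $T_I$ by a Neumann series.

(3) Under these hypotheses, Dor's theorem [Do] provides disjoint measurable sets $E_i$ with $\|a_i1_{E_i}\|_p\ge c(K,p)>0$. Choose unit vectors $y_i\in L_q$, supported on $E_i$, that norm $a_i1_{E_i}$. The map $f\mapsto(\langle y_i,f\rangle)_i$ is a contraction from $L_p$ to ℓ_p. Hence the matrix $(\langle y_i,a_j\rangle)$ is bounded on ℓ_p, and its diagonal is bounded away from zero. Part (2) gives a finite partition such that $(a_i)$ satisfies a lower ℓ_p-estimate on each class. ∎

We do not know whether η can be removed from Theorem A, or whether $\sup_pr_p(\varepsilon)$ is finite.
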